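\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\O{\mathcal O}
\def\eps{\varepsilon}
\def\d{\partial}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Bloch wave packets without a gap condition]
{Semiclassical wave packets in periodic potentials without a gap condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

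\begin{abstract}
We study the semiclassical Schr\"odinger equation with a smooth periodic potential and a slowly varying external potential, in any dimension. We show that the Bloch wave packet approximation of Carles and Sparber needs no hypothesis on the band structure. For every periodic potential, every band and almost every initial point in phase space, it holds with the same error $\O(\sqrt\eps)$, through any number of band crossings. It is valid up to Ehrenfest time if, for instance, the external potential is confining. The main step is a theorem on the Bloch variety: for every smooth periodic potential, outside a set of codimension two, the bands cross only in pairs and only transversally.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}
Let $\Gamma\subset\R^d$ be a lattice, $d\ge1$, and let $V_\Gamma$ be a smooth, real, $\Gamma$-periodic function. This paper concerns the limit $\eps\to0$ in
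\begin{equation}\label{eq:S}
i\eps\d_t\psi^\eps+\frac{\eps^2}2\Delta\psi^\eps
=V_\Gamma\Big(\frac x\eps\Big)\psi^\eps+V(x)\psi^\eps,
\qquad \psi^\eps_{\mid t=0}=\psi_0^\eps .
\end{equation}

\begin{hyp}\label{hyp:V}
The potential $V$ is real and of class $C^3$, with bounded derivatives of orders two and three.
\end{hyp}

Carles and Sparber \cite{CS} extended the method of coherent states \cite{Hag80,CR} to \eqref{eq:S}. They proved that a wave packet in a Bloch band follows the flow given by the Peierls substitution, with an $L^2$ error $C\sqrt\eps e^{Ct}$, provided that the band stays uniformly separated from the others along the trajectory. Watson, Lu and Weinstein \cite{WLW} found the next term of the expansion, again for an isolated band.

The known wave packet expansions at a crossing require its local form to be given. Watson and Weinstein \cite{WW} treat the passage through one crossing for $d=1$, where Hill's theory provides that form. Hagedorn \cite{Hag94} and Fermanian Kammerer, Lasser and Robert \cite{FLR1,FLR2} treat systems in which two smooth eigenvalues are assumed to cross transversally. For conical intersections, see \cite{Hag94,FGH}.

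Our aim is to make no assumption on the bands. A crossing set of codimension two is missed by almost every trajectory. Crossings along hypersurfaces cannot be discarded in this way. They do occur, for instance for separable potentials, and they are met by open sets of trajectories. If two bands had a contact of order $n\ge2$ along a hypersurface, adiabatic theory \cite{BF} would predict an error $\eps^{1/(n+1)}$. We prove that such contacts never occur for the operator $-\frac12\Delta+V_\Gamma$, and we deduce that the rate $\sqrt\eps$ holds for every $V_\Gamma$.

\subsection{Bloch bands and wave packets}
Let $\Gamma^*$ be the dual lattice, $Y=\R^d/\Gamma$ and $D=-i\nabla$. For $k\in\R^d$, the operator
\[
H(k)=\tfrac12(D_y+k)^2+V_\Gamma(y)\quad\text{on }L^2(Y)
\]
has eigenvalues $E_1(k)\le E_2(k)\le\dots$

\begin{definition}
A pair $(k_0,\lambda_0)$ with $\lambda_0\in\spec H(k_0)$ is \emph{regular} in each of two cases:
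\begin{itemize}
\item $\lambda_0$ is simple;
\item $\lambda_0$ is double and splits, for $k$ near $k_0$, into two real-analytic eigenvalues $E$ and $E'$, with analytic orthogonal eigenprojectors of rank one, such that $\nabla E(k_0)\ne\nabla E'(k_0)$.
\end{itemize}
The remaining pairs form the \emph{exceptional set} $\mathcal E\subset\R^{d+1}$. A \emph{branch} is the germ $(E,\Pi)$ of an analytic eigenvalue and of its rank one projector at a regular pair.
\end{definition}

Suppose that $E_m(p_0)$ is simple. We solve
\begin{equation}\label{eq:flow}
\dot q=\nabla E(p),\qquad \dot p=-\nabla V(q),\qquad (q,p)_{\mid t=0}=(q_0,p_0),
\end{equation}
where the branch $E$ equals $E_m$ near $p_0$ and is continued analytically along $p(t)$. Thus the band index may change at a crossing. The solution is defined as long as $(p,E(p))$ stays away from $\mathcal E$.

Fix a normalized eigenfunction $\chi_m(\cdot,p_0)$. Let $\chi(t)$ be the unit vector in the range of $\Pi(p(t))$ determined by $\chi(0)=\chi_m(\cdot,p_0)$ and $\jp{\chi,\dot\chi}=0$. For an isolated band, this is the Bloch function multiplied by the Berry phase factor of \cite{CS}. Let $v$ solve the envelope equation
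\begin{equation}\label{eq:v}
i\d_tv=\tfrac12D_z\cdot\nabla^2E(p(t))D_zv+\tfrac12z\cdot\nabla^2V(q(t))z\,v,
\qquad v_{\mid t=0}=u_0 .
\end{equation}
The wave packet is
\begin{equation}\label{eq:wp}
\varphi^\eps(t,x)=\eps^{-d/4}\,v\Big(t,\frac{x-q(t)}{\sqrt\eps}\Big)\,
\chi\Big(t,\frac x\eps\Big)\,e^{i\phi(t,x)/\eps},
\end{equation}
where
\[
\phi(t,x)=p(t)\cdot(x-q(t))+\int_0^t\big(p\cdot\dot q-E(p)-V(q)\big)\,ds .
\]
Finally, $\Theta(t)\ge1$ denotes the supremum over $[0,t]$ of the norm of the linearized flow of \eqref{eq:flow} along the trajectory.

\subsection{Main results}

\begin{theorem}\label{th:main}
Let $V_\Gamma$ be any smooth real periodic potential, let $V$ satisfy Assumption~\ref{hyp:V}, and let $m\ge1$. For almost every $(q_0,p_0)\in\R^{2d}$, the eigenvalue $E_m(p_0)$ is simple, \eqref{eq:flow} has a solution for all $t\ge0$, and the following holds. For every $u_0\in\mathcal S(\R^d)$, the solution of \eqref{eq:S} with $\psi_0^\eps=\varphi^\eps(0)$ satisfies the estimates below, with constants independent of $\eps\in(0,1]$.
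\begin{itemize}
\item[(i)] For every $T>0$,
\[
\sup_{0\le t\le T}\|\psi^\eps(t)-\varphi^\eps(t)\|_{L^2}\le C_T\sqrt\eps .
\]
\item[(ii)] If $E(p(t))$ is bounded for $t\ge0$, which is automatic when $V$ is bounded below, then for some $C$ and $N$,
\[
\|\psi^\eps(t)-\varphi^\eps(t)\|_{L^2}\le C\sqrt\eps\,\jp t^N\Theta(t)^3,\qquad t\ge0 .
\]
\item[(iii)] If $q(t)$ is bounded for $t\ge0$, which is automatic when $V\to+\infty$ at infinity, then
\[
\|\psi^\eps(t)-\varphi^\eps(t)\|_{L^2}\le C\sqrt\eps\,e^{Ct},\qquad t\ge0 .
\]
The same holds if $E(p(t))$ is bounded and $\nabla V$ is periodic with respect to some lattice, for example constant.
\end{itemize}
\end{theorem}

Let $\vartheta=\limsup_{t\to\infty}t^{-1}\ln\Theta(t)$, which is finite in case (iii). By (ii), the error tends to zero uniformly for $t\le C_0\ln\frac1\eps$ whenever $C_0<1/(6\vartheta)$. This is the time scale familiar from the case $V_\Gamma=0$ \cite{CR}, so the crossings do not shorten it.

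Theorem~\ref{th:main} rests on the following statement.

\begin{theorem}\label{th:bands}
For every smooth real periodic potential on $\R^d$, the set $\mathcal E$ is closed and semianalytic, of dimension at most $d-2$. It is empty if $d=1$.
\end{theorem}

In particular, three bands never meet along a hypersurface, and two bands are never tangent along one. The closest results that we know are the irreducibility theorems for the Bloch variety, due to Kn\"orrer and Trubowitz \cite{KT} for $d=2$ and to Liu \cite{Liu} in any dimension; see \cite{Kuc} for background. Irreducibility does not tell how the variety intersects itself, which is what matters here.

\begin{remark}
The order $\sqrt\eps$ is optimal for the ansatz \eqref{eq:wp}: a crossing can excite a second packet of that size \cite{WW}. For $d\ge2$ some initial points must be excluded, since a constant force can drive $p(t)$ into a Dirac point \cite{FW}, where the branch ceases to exist. We do not prove the bound $e^{Ct}$ for every $V$ allowed by Assumption~\ref{hyp:V}. On a general unbounded trajectory we have no exponential bound for $\Theta$, and if the band energy is unbounded we obtain only (i).
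\end{remark}

In Section~\ref{sec:app} we construct an approximate solution without using a gap. Section~\ref{sec:complex}, the main part of the paper, bounds the dimension of the degenerate locus of the complex Bloch variety. In Section~\ref{sec:flow} we prove Theorem~\ref{th:bands} and study the flow \eqref{eq:flow}. Section~\ref{sec:stab} completes the proof of Theorem~\ref{th:main}.

\section{Construction of an approximate solution}\label{sec:app}

\subsection{The equation in the moving frame}
Consider any solution of \eqref{eq:flow} on $[0,T]$. Define the gap
\[
g(t)=\dist\big(E(p(t)),\ \spec H(p(t))|_{\ker\Pi(p(t))}\big),
\]
which may vanish. Let $M\ge2$ be a bound on $[0,T]$ for $|p|$, $|\dot p|$, $|\ddot p|$, and for the derivatives of order at most three of $E$ and $\Pi$ at $p(t)$. We write $a\lesssim b$ if $a\le CM^Nb$, where $C$ and $N$ depend only on $d$, $\Gamma$, $V_\Gamma$, $V$ and $u_0$. Put $\Theta=\Theta(T)$.

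As in \cite{CS}, we associate with a profile $U(t,z,y)$ the function
\[
\mathcal WU=\eps^{-d/4}U\Big(t,\frac{x-q}{\sqrt\eps},\frac x\eps\Big)e^{i\phi/\eps}.
\]
Fix an integer $s>d/2$ and write $\|U\|$ for the norm of $L^2_zH^s_y$. Then $\|\mathcal WU\|_{L^2}\le C\|U\|$. A direct computation using \eqref{eq:flow} gives
\begin{equation}\label{eq:conj}
\Big(i\eps\d_t+\frac{\eps^2}2\Delta-V_\Gamma\Big(\frac x\eps\Big)-V\Big)\mathcal WU
=\eps\,\mathcal W\mathcal LU,
\qquad \mathcal L=-\frac A\eps-\frac{\mathsf B}{\sqrt\eps}+\mathcal L_2,
\end{equation}
where
\begin{gather*}
A=H(p)-E(p),\qquad B=D_y+p-\nabla E(p),\qquad \mathsf B=B\cdot D_z,\\
\mathcal L_2=i\d_t-\tfrac12D_z^2-V^\eps,\qquad
V^\eps=\eps^{-1}\big(V(q+\sqrt\eps z)-V(q)-\sqrt\eps\,\nabla V(q)\cdot z\big).
\end{gather*}
Note that $|V^\eps|\le C|z|^2$ and $|V^\eps-\frac12z\cdot\nabla^2V(q)z|\le C\sqrt\eps|z|^3$.

The propagator of \eqref{eq:v} is unitary and preserves $\mathcal S(\R^d)$. It conjugates the operators $(z,D_z)$ to their images under the linearized flow \cite{CR}. Hence
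\begin{equation}\label{eq:env}
\|z^\alpha D_z^{\alpha'}v(t)\|_{L^2}\le C_{\alpha\alpha'}\Theta^{|\alpha|+|\alpha'|}.
\end{equation}

\subsection{Correctors without a gap}
We replace the reduced resolvent used in \cite{CS} by a regularized one, a device from adiabatic theory without a gap \cite{AE,Teu}. We iterate it once in order to avoid a logarithmic loss.

\begin{lemma}\label{lem:app}
If $\sqrt\eps\,\Theta\le1$, there is a profile $U_{\rm app}$, of class $C^1$ in $t$, Schwartz in $z$ and smooth in $y$, such that on $[0,T]$
\[
\|U_{\rm app}-v\chi\|\lesssim\sqrt\eps\,\Theta,\qquad
\|\mathcal LU_{\rm app}\|\lesssim\Theta^3\Big(\sqrt\eps+\frac{\eps|\dot p|}{g^2+\eps}\Big).
\]
\end{lemma}

\begin{proof}
For each fixed $r\ge0$ we have the elliptic estimate $\|u\|_{H^{r+2}}\lesssim\|Au\|_{H^r}+\|u\|_{L^2}$. Applying it to the derivatives of the identity $(H-E)\Pi=0$, we get $\|\d^\alpha\Pi\|_{L^2\to H^r}\lesssim1$ for $|\alpha|\le3$.

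Set $\chi_j=(\d_j\Pi)\chi$ and $\chi_{jl}=(\d_j\d_l\Pi)\chi$. The same identity gives
\[
A\chi=0,\qquad A\chi_j+B_j\chi=0,\qquad
A\chi_{jl}+B_j\chi_l+B_l\chi_j=(\d_j\d_lE-\delta_{jl})\chi .
\]
Let
\[
U_0=v\chi,\qquad U_1=\sum_j\chi_jD_jv,\qquad U_2=\tfrac12\sum_{j,l}\chi_{jl}D_jD_lv,
\]
and let $f=iv\dot\chi$. By these relations and \eqref{eq:v},
\begin{align*}
\mathcal L(U_0+\sqrt\eps U_1+\eps U_2)-f
&=\big(\tfrac12z\cdot\nabla^2V(q)z-V^\eps\big)U_0\\
&\quad+\sqrt\eps(\mathcal L_2U_1-\mathsf BU_2)+\eps\mathcal L_2U_2 .
\end{align*}
By \eqref{eq:env}, the right-hand side has norm $\lesssim\sqrt\eps\,\Theta^3+\eps\Theta^4\lesssim\sqrt\eps\,\Theta^3$.

It remains to remove $f$. Note that $\Pi f=0$, and that $f$ carries a factor $\dot p$, because $\dot\chi=\sum\dot p_j\chi_j$. Put
\[
R_\pm=(1-\Pi)(A+\Pi\pm i\sqrt\eps)^{-1},\qquad G=\tfrac12(R_++R_-),\qquad
\mu=1+(g^2+\eps)^{-1/2}.
\]
Then $\sqrt\eps\mu\le2$ and $1-AG=\Pi+\eps R_+R_-$. As operators from $H^r$ to $H^{r+2}$, we have $\|R_\pm\|\lesssim\mu$ and $\|\dot R_\pm\|\lesssim\mu^2$. Define
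\[
U_3=\eps Gf-\eps^{3/2}G\mathsf BGf .
\]
Then $\|U_3\|\lesssim\sqrt\eps\,\Theta$, and
\[
f+\mathcal LU_3=\eps R_+R_-(f-\sqrt\eps\,\mathsf BGf)+\eps\,\mathsf BG\mathsf BGf
-\sqrt\eps\,\Pi\mathsf BGf+\mathcal L_2U_3 .
\]
The first two terms have norm $\lesssim\eps\mu^2|\dot p|\Theta^2$. For the third, differentiating $\Pi(H-E)=0$ gives $\Pi B_jG=-(\d_j\Pi)AG$. Since $\|AG\|_{L^2\to L^2}\le1$, this term is $\lesssim\sqrt\eps\,\Theta$. In $\mathcal L_2U_3$, the terms containing $\dot G$ are $\lesssim\eps\mu^2|\dot p|\Theta$, and the others are $\lesssim\eps\mu\Theta^3\lesssim\sqrt\eps\,\Theta^3$. We take $U_{\rm app}=U_0+\sqrt\eps U_1+\eps U_2+U_3$.
\end{proof}

\section{Degenerate points of the complex Bloch variety}\label{sec:complex}

In this section $k=\xi+i\eta\in\C^d$ and $k^2=k\cdot k$. Eigenvalues are counted with algebraic multiplicity, and we use analytic perturbation theory \cite{Kato} freely. After shifting $\lambda$, we may assume that $V_\Gamma$ has mean zero. Let
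\[
\mathcal B=\{(k,\lambda)\in\C^{d+1}:\lambda\in\spec H(k)\}.
\]
The free operator $H_0(k)$ is normal, with eigenvalues $\frac12(k+b)^2$, $b\in\Gamma^*$. Every eigenvalue of $H(k)$ lies within $\|V_\Gamma\|_\infty$ of one of these. Therefore
\begin{equation}\label{eq:apriori}
|\lambda|\le\RE\lambda+|\eta|^2+C\quad\text{on }\mathcal B .
\end{equation}

Locally, $\mathcal B$ is the zero set of the holomorphic function $F(k,\lambda)=\prod(\lambda-E)$, where $E$ runs over the eigenvalues of $H(k)$ in a small fixed disc. We call a point of $\mathcal B$ \emph{degenerate} if its multiplicity is at least three, or if its multiplicity is two and the discriminant $(E-E')^2$ vanishes there to order at least three in $k$. The degenerate points form the set
\[
\mathcal Z=\{F=\d_\lambda F=\d_\lambda^2F=0\}\cup
\{F=0,\ dF=0,\ \operatorname{rank}\operatorname{Hess}F\le1\}.
\]
It is a closed analytic subset of $\C^{d+1}$, invariant under $\Gamma^*$.

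\begin{proposition}\label{prop:Z}
We have $\dim_\C\mathcal Z\le d-2$. If $d=1$, then $\mathcal Z=\emptyset$.
\end{proposition}

We shall follow a hypothetical component of dimension at least $d-1$ to a region where $\eta$ is large and has at most one resonant direction. There $H(k)$ is very close to a direct sum of perturbed Hill operators, and we show that the near-degeneracies of this sum form a set too small to contain the component. The use of large imaginary quasimomenta goes back to Thomas \cite{Tho}; see also \cite{KT}. The gauge transform and the reduction to Hill operators are adapted from high energy perturbation theory for real $k$; see \cite{PS,Vel}.

\subsection{Hill operators}
Fix a primitive vector $\beta\in\Gamma^*$. On the circle of length $2\pi/|\beta|$, let
\[
h(\kappa)=\tfrac12(D+\kappa)^2+w,\qquad
w(x)=\sum_{n\in\Z}\widehat V_\Gamma(n\beta)e^{in|\beta|x},\qquad\kappa\in\C .
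\]
The function $w$ is real and smooth, with mean zero.

\begin{lemma}\label{lem:hill}
There are $r_0,c,C>0$ such that the following holds for all bounded operators $Q$ with $\|Q\|\le c$.

{\rm(a)} For all $\kappa$ and $e$,
\[
\|(h(\kappa)+Q-e)^{-1}\|\le C\big(1+\dist(e,\spec(h(\kappa)+Q))^{-2}\big).
\]
In particular, $\spec(h(\kappa)+Q)$ lies within $C\|Q\|^{1/2}$ of $\spec h(\kappa)$.

{\rm(b)} Let $e_0\in\spec h(\kappa_0)$ and $\sigma=\jp{e_0}^{1/2}$. There is a disc of radius at most $C\sigma$, containing $\{|e-e_0|\le c\}$, with the following property. For $|\kappa-\kappa_0|\le r_0$, the operator $h(\kappa)+Q$ has no spectrum on its boundary, and it has a fixed number $n\in\{1,2\}$ of eigenvalues $e_j$ inside. We call these a \emph{cluster}. There are \emph{labels} $x_j\in|\beta|\Z$, independent of $\kappa$ and $Q$, with $\jp{\kappa_0+x_j}\le C\sigma$, such that in a suitable order
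\begin{equation}\label{eq:label}
|e_j-\tfrac12(\kappa+x_j)^2|\le C(\sigma^{-1}+\|Q\|).
\end{equation}
If $e_j^0(\kappa)$ denote the eigenvalues of the cluster for $Q=0$, then in a suitable order
\begin{equation}\label{eq:holder}
|e_j-e_j^0|\le C\|Q\|^{1/2}.
\end{equation}

{\rm(c)} If $n=2$, the function $\mathcal D^0(\kappa)=\sigma^{-2}(e_1^0-e_2^0)^2$ satisfies
\[
|\mathcal D^0|+|\d_\kappa\mathcal D^0|+|\d_\kappa^2\mathcal D^0|\ge c\quad\text{at }\kappa_0 .
\]
\end{lemma}

\begin{proof}
Estimate \eqref{eq:holder} follows from (a) by following the eigenvalues of $h+tQ$, $0\le t\le1$. Part (a) is trivial unless $e$ lies within $\|w\|_\infty+2$ of a free eigenvalue. So we work near a free eigenvalue $\frac12X^2$, where $X=\kappa_0+x_1$.

Suppose first that $|X|$ is large. For $X'\in X+|\beta|\Z$ we have
\[
|X'^2-X^2|\ge|X|\min(|X'-X|,|X'+X|).
\]
Hence at most one other free eigenvalue lies at distance less than $|\beta||X|/4$ from $\frac12X^2$, and its label $x_2$ satisfies $|x_1-x_2|\asymp|X|\asymp\sigma$. Choose a circle centred at $\frac12X^2$, of radius comparable to $\sigma$, which encloses at most these two and stays at distance $c\sigma$ from the free spectrum for $|\kappa-\kappa_0|\le r_0$.

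The Riesz projector of $h+Q$ for this circle is $P_0+\O(\sigma^{-1})$, where $P_0$ is the free one. Write its range as a graph over the range of $P_0$. On it, $h+Q$ acts by the matrix
\[
\operatorname{diag}\big(\tfrac12(\kappa+x_j)^2\big)+P_0(w+Q)P_0+\O(\sigma^{-1}).
\]
Moreover $P_0wP_0=\O(\sigma^{-1})$, because $w$ is smooth and has mean zero. Gershgorin's theorem gives \eqref{eq:label}. Cramer's rule gives (a) on this range, and on the complementary subspace the resolvent is bounded by Cauchy's formula. Finally, \eqref{eq:label} and Cauchy's inequalities give $\d_\kappa^2\mathcal D^0(\kappa_0)=2\sigma^{-2}(x_1-x_2)^2+\O(\sigma^{-2})$, which proves (c).

Suppose now that $|X|$ is bounded. By periodicity, $\kappa_0$ may be taken in a compact set. The eigenvalues of $h(\kappa)$ are, with multiplicity, the roots of
\[
\mathcal F(e)=2\cos(2\pi\kappa/|\beta|),
\]
where $\mathcal F$ is Hill's discriminant. Since $w$ is real, $\mathcal F$ is a real entire function of order $\frac12$ whose zeros are real and simple \cite{MW}. By Laguerre's theorem, the zeros of $\mathcal F'$ are real and simple too. So all multiplicities are at most two. Near a double root $e_*$, the function $(e_1^0-e_2^0)^2$ is a nonvanishing multiple of $2\cos(2\pi\kappa/|\beta|)-\mathcal F(e_*)$, which vanishes to order at most two. All the assertions now follow by compactness.
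\end{proof}

The last paragraph proves Proposition~\ref{prop:Z} for $d=1$. From now on $d\ge2$. Let $\mathcal Z'$ be the union of the irreducible components of $\mathcal Z$ of dimension at least $d-1$. We assume that $\mathcal Z'\neq\emptyset$ and seek a contradiction.

\subsection{Reaching a region with a single resonance}
We use the following form of the maximum principle.

\smallskip\noindent
(MP) \emph{Let $\mathcal C\subset\C^{d+1}$ be a closed irreducible analytic set of positive dimension, let $O$ be an open set meeting $\mathcal C$, and let $f$ be entire. If $\RE f\to+\infty$ at infinity on $\mathcal C\cap\overline O$, then the minimum of $\RE f$ on this set is attained on $\d O$.}

\smallskip\noindent
Indeed, an interior minimum forces $f$ to be constant on $\mathcal C$. Then $\mathcal C\cap\overline O$ is compact, and $\mathcal C$, being connected and noncompact, meets $\d O$.

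Since $V_\Gamma$ is smooth, a diagonal argument gives a continuous nondecreasing function $R=R(\tau)\ge1$ such that, as $\tau\to\infty$,
\begin{equation}\label{eq:R}
R\to\infty,\qquad R=\tau^{o(1)},\qquad
\sum_{|\gamma|>\sqrt R}|\widehat V_\Gamma(\gamma)|=\O(\tau^{-J})\quad\text{for every }J .
\end{equation}

\begin{lemma}\label{lem:reach}
There are a function $\Lambda(\tau)=\tau^{1-o(1)}\le\tau$, a primitive $\beta\in\Gamma^*$, and a sequence of points $(k^\circ,\lambda^\circ)\in\mathcal Z'$ with $\tau:=|\eta^\circ|\to\infty$, such that $|\xi^\circ|\le C$, $\RE\lambda^\circ\le C$, and
\begin{equation}\label{eq:nonres}
|\gamma\cdot\eta^\circ|\ge\Lambda(\tau)\quad
\text{for all }\gamma\in\Gamma^*\setminus\Z\beta\text{ with }|\gamma|\le R(\tau).
\end{equation}
\end{lemma}

\begin{proof}
For large $A$, the Borel--Cantelli lemma provides $t_1,t_2\in\R^d$ such that
\[
|(\gamma\cdot t_1)(\gamma'\cdot t_2)-(\gamma\cdot t_2)(\gamma'\cdot t_1)|
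\ge c(|\gamma|+|\gamma'|)^{-A}
\]
for all linearly independent $\gamma,\gamma'\in\Gamma^*$. Let $P$ be the plane spanned by $t_1$ and $t_2$, and put $\Lambda=\tau R^{-A-2}$. Fix $(k_*,\lambda_*)\in\mathcal Z'$. By Cramer's rule:

\smallskip\noindent
$(*)$ \emph{If $\eta\in\eta_*+P$ and $\tau=|\eta|$ is large, then all $\gamma\in\Gamma^*$ with $|\gamma|\le R$ and $|\gamma\cdot\eta|\le\Lambda$ lie on one line through the origin.}

\smallskip
The set $\mathcal Z'\cap\{k\in k_*+P+iP\}$ has an irreducible component $\mathcal C$ of positive dimension through $(k_*,\lambda_*)$. For large $\tau_0<\tau_1$, let
\[
U=\{|\eta|<\tau_0\}\cup\bigcup_\beta
\big\{|\beta\cdot\eta|<\Lambda(|\eta|),\ |\eta|<\tau_1\big\},
\]
where $\beta$ runs over the primitive vectors with $|\beta|\le R(\tau_0)$. By \eqref{eq:apriori}, we may apply (MP) with $O=\{\eta\in U\}$ and $f=\lambda+\epsilon k^2$. For small $\epsilon>0$, this gives a point of $\mathcal C$ with $\eta\in\d U$ and $\RE\lambda\le\RE\lambda_*+1$. There are two possibilities.

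If $|\eta|=\tau_1$, then $|\beta\cdot\eta|\le\Lambda$ for one of the finitely many $\beta$ above. By $(*)$, condition \eqref{eq:nonres} holds for this $\beta$.

If $|\eta|<\tau_1$, then $|\gamma\cdot\eta|\ge\Lambda$ for all $0<|\gamma|\le R(|\eta|)$. For $|\eta|=\tau_0$ this holds because $\eta\notin U$. For $|\eta|>\tau_0$ it follows from $(*)$, because $|\beta\cdot\eta|=\Lambda$ for some $\beta$. So \eqref{eq:nonres} holds for every $\beta$.

If, for some $\tau_0$, the first possibility occurs for all $\tau_1$, we conclude by the pigeonhole principle. Otherwise the second occurs for arbitrarily large $\tau_0$, and any fixed $\beta$ will do. Finally, a translation by $\Gamma^*$ makes $\xi^\circ$ bounded.
\end{proof}

\subsection{Reduction to a sum of Hill operators}
Fix $\beta$ and the sequence given by Lemma~\ref{lem:reach}. Write $k=\kappa\hat\beta+k_\perp$, where $\hat\beta=\beta/|\beta|$ and $\hat\beta\cdot k_\perp=0$. A \emph{line} is a coset $L=b+\Z\beta$ in $\Gamma^*$. It is determined by $l=b_\perp$, and these vectors form a lattice in $\beta^\perp$.

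Let $N\ge2$ be an integer, to be chosen at the end, and put $\delta=\tau^{-N}$. In the rest of this section, statements hold for $\tau$ large enough depending on $N$. Except in the next proof, \emph{the constants $c$, $C$ and $\nu$ do not depend on $N$}.

\begin{lemma}\label{lem:gauge}
For $|k-k^\circ|\le\Lambda/(2R)$, the operator $H(k)$ is similar to $\widetilde H(k)$ plus an operator of norm at most $\delta^{31}$. Here $\widetilde H=\bigoplus_LH_L$ in the Fourier basis, with
\[
H_L(k)=\tfrac12(k_\perp+l)^2+h(\kappa+\hat\beta\cdot b)+Q_L(k),
\qquad\|Q_L\|\le\tau^{-9/10},
\]
and $Q_L$ is holomorphic in $k$.
\end{lemma}

\begin{proof}
We use the algebra norm $\|S\|_*=\sum_\gamma\sup_b|S_{b+\gamma,b}|$, which dominates the operator norm. By \eqref{eq:R}, the frequencies of $V_\Gamma$ larger than $\sqrt R$ can be put in the error.

Consider an operator $H_0+A+B$, where $A$ connects only points of the same line and $B$ only points of different lines. Suppose that both have bandwidth $\O(\sqrt R)$, that $\|A\|_*=\O(1)$, and that $\|B\|_*=\O(\Lambda^{-j})$. Initially this holds with $j=0$. We have
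\[
\IM\big(\tfrac12(k+b+\gamma)^2-\tfrac12(k+b)^2\big)=\gamma\cdot\eta\quad\text{for every }b,
\]
and $|\gamma\cdot\eta|\ge\Lambda/2$ for the $\gamma$ occurring in $B$, by \eqref{eq:nonres}. Hence $[H_0,S]=-B$ has a holomorphic solution with $\|S\|_*\le2\|B\|_*/\Lambda$. The operators $(1+S)^{\pm1}$ preserve the domain of $H_0$, and
\[
(1+S)^{-1}(H_0+A+B)(1+S)=H_0+A+(1+S)^{-1}\big([A,S]+BS\big).
\]
The last term is $\O(\Lambda^{-j-1})$. Truncating the Neumann series at order $32N$ costs $o(\delta^{31})$ and keeps the bandwidth $\O(\sqrt R)$. We split the result into its two parts and repeat. After $32N$ steps, $B=o(\delta^{31})$, and $A$ has changed by $\O(\Lambda^{-1})$ in total.
\end{proof}

Let
\[
\Sigma=\{(k,\lambda)\in\mathcal Z:\ |k-k^\circ|\le1,\ \RE\lambda\le\RE\lambda^\circ\}.
\]
On $\Sigma$ we have $|\lambda|\le C\tau^2$, by \eqref{eq:apriori}. If $H_L(k)$ has an eigenvalue within $\delta$ of $\lambda$, then $L$ contains a point of norm at most $C\tau$. By Lemma~\ref{lem:hill}, all such eigenvalues of $H_L(k)$ come from one cluster, and this cluster has $\sigma\le C\tau$.

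\begin{lemma}\label{lem:alt}
At each $(k,\lambda)\in\Sigma$, one of the following holds.
\begin{itemize}
\item[(A)] Three different blocks $H_L(k)$ have an eigenvalue within $\delta$ of $\lambda$.
\item[(B)] Two different blocks have eigenvalues $E$ and $E'$ within $\delta$ of $\lambda$. In addition, either one of these blocks has a second such eigenvalue, or $E$ and $E'$ are simple in their blocks and $|\nabla(E-E')(k)|\le\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Each block has at most two eigenvalues within $\delta$ of $\lambda$. So the claim is clear if $\widetilde H(k)$ has three or more of them. Otherwise, some circle centred at $\lambda$, of radius less than $\delta$, is at distance at least $\delta/8$ from $\spec\widetilde H(k)$. On this circle the resolvent is $\O(\delta^{-2})$, by Lemma~\ref{lem:hill}(a). For $\mu$ on the circle, taking the real part of the quadratic form gives
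\[
\|(D+k)u\|\le C\big(\tau\|u\|+\|(\widetilde H(k)-\mu)u\|\big).
\]
Hence the resolvent bound persists on the ball $|k'-k|\le\delta^3$.

On this ball, the resolvents of $\widetilde H$ and of the conjugate of $H$ differ by $\O(\delta^{27})$ on the circle. So the two operators have the same number of eigenvalues inside. Since $(k,\lambda)\in\mathcal Z$, this number is two. The power sums of the eigenvalues, centred at $\lambda$, are traces of contour integrals of rank at most two. Therefore the two discriminants differ by $\O(\delta^{27})$. That of $H$ vanishes to order three at $k$. By Cauchy's inequalities, all derivatives of order at most two of the discriminant $(E-E')^2$ of $\widetilde H$ are bounded by $\delta^{20}$ at $k$.

If $E$ and $E'$ belonged to one block, they would form a cluster. This is excluded by Lemma~\ref{lem:hill}(c), \eqref{eq:holder} and Cauchy's inequalities on a $\kappa$-disc of radius $r_0$. So they belong to different blocks, and $a=E-E'$ is holomorphic and bounded by $2\delta$ on the ball. At $k$ we have $|a|\le\delta^{10}$ and $|\nabla^2a|\le C\delta^{-5}$. Thus $2(\d_ja)^2=\d_j^2(a^2)-2a\,\d_j^2a=\O(\delta^5)$.
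\end{proof}

\subsection{Covering the near-degeneracies}

\begin{lemma}\label{lem:thin}
Let $f_1,f_2$ be holomorphic near the closed unit polydisc of $\C^d$, and let $M,\nu\ge1$. Assume, for $j=1,2$, that $|f_j|\le M$, that $|f_j|\ge1/M$ where $|z_j|=1$, and that $f_j$ has at most $\nu$ zeros in the variable $z_j$. If $r:=M^3\epsilon^{1/\nu^3}\le c$, then the set
\[
\{z:\ \max_i|z_i|\le\tfrac14,\ |f_1(z)|+|f_2(z)|\le\epsilon\}
\]
can be covered by $Cr^{4-2d}$ balls of radius $r$. The constants depend only on $\nu$ and $d$.
\end{lemma}

\begin{proof}
Write $z=(z_1,z_2,z')$. Let $P_j$ be the monic polynomial in $z_j$ that has the same zeros as $f_j$ in the unit disc. The maximum principle gives $|P_j|\le2^\nu M|f_j|$. We may assume $\deg P_j\ge1$, since otherwise the set is empty. The function
\[
R_1(z_1,z')=\prod_{w:\,P_2(z_1,w,z')=0}f_1(z_1,w,z')
\]
is holomorphic, and $|R_1|\ge M^{-\nu}$ for $|z_1|=1$. It has $\deg P_1\deg P_2\le\nu^2$ zeros in $z_1$. To see this, replace $f_1$ by $P_1$, and compute the winding number by shrinking the roots of $P_1$ to the origin. Let $\widetilde P_1(z_1,z')$ be the monic polynomial with these zeros.

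At a point of our set, some root $w$ lies within $2(M\epsilon)^{1/\nu}$ of $z_2$. So $|R_1|\le CM^{\nu+1}\epsilon^{1/\nu}$ there, and the maximum principle gives
\[
|\widetilde P_1|\le CM^{2\nu+1}\epsilon^{1/\nu}\le Cr^{\nu^2}.
\]
Define $\widetilde P_2(z_2,z')$ symmetrically. Our set lies within $Cr$ of $X=\{\widetilde P_1=\widetilde P_2=0\}$, which is a branched covering of the $z'$-polydisc of degree at most $\nu^4$. If $d=2$, this finishes the proof.

If $d>2$, the sum $u(z')$ of $|z|^2$ over the fibre, with multiplicities, is bounded, continuous and plurisubharmonic. The volume of $X$ over the polydisc of radius $\frac12$ is at most $C\int(dd^cu)^{d-2}$. This is bounded, by the Chern--Levine--Nirenberg inequality. By Lelong's inequality, a ball of radius $r$ centred on $X$ contains volume at least $cr^{2d-4}$ of $X$; see \cite[Ch.~III]{Dem} for both facts. So an $r$-separated subset of $X$ over the polydisc of radius $\frac14$ has at most $Cr^{4-2d}$ points.
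\end{proof}

Three lines lying in one plane need a separate estimate. Let $b_1,b_2,b_3$ belong to different lines, with $l_i=l_1+y_i\omega$ for a unit vector $\omega$. Put
\[
\alpha=(y_2-y_3,\ y_3-y_1,\ y_1-y_2),\qquad x_i=\hat\beta\cdot b_i .
\]
Since $\sum\alpha_i=\sum\alpha_iy_i=0$, the function
\[
G_b(\kappa)=\tfrac12\sum_i\alpha_i(k+b_i)^2
=\tfrac12\sum_i\alpha_i\big(y_i^2+(\kappa+x_i)^2\big)
\]
is an affine function of $\kappa$ alone. Given $\kappa_0\in\C$, set $\mu_b=|G_b(\kappa_0)|+|G_b'|$.

\begin{lemma}\label{lem:geom}
We have $\mu_b\ge c$ and $|\alpha_i|\le C\mu_b\jp{\kappa_0+x_i}^{1/2}$.
\end{lemma}

\begin{proof}
By symmetry, take $i=1$. In the basis $(\hat\beta,\omega)$, write $u=b_2-b_1=y_2(s,1)$ and $u'=b_3-b_1=y_3(s',1)$. We may assume $|s|\ge|s'|$. The numbers $|y_2|$, $|y_3|$ and $|\alpha_1|$ are bounded below. We compute $2G_b(\kappa_0)=2(\kappa_0+x_1)A+B$, where
\begin{align*}
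A&=G_b'=y_2y_3(s-s'),\\
B&=y_3|u|^2-y_2|u'|^2=y_2y_3(1+s^2)\alpha_1+y_3(s+s')A .
\end{align*}
If $A\ne0$, then $|A|\ge c$, because $|A|$ is the area spanned by two lattice vectors. If $A=0$, then $|B|\ge c$. Hence $\mu_b\ge c$.

Next, $|y_2y_3|(1+s^2)\ge|u||u'|\ge c|\alpha_1|$ and $|s+s'|\le1+s^2$. Solving for $\alpha_1$, we get
\[
|\alpha_1|\le C\frac{|B|}{|\alpha_1|}+C|A|
\le C\mu_b\Big(1+\frac{\jp{\kappa_0+x_1}}{|\alpha_1|}\Big).
\]
This proves the claim if $|\alpha_1|\ge\jp{\kappa_0+x_1}^{1/2}$. Otherwise it follows from $\mu_b\ge c$.
\end{proof}

\begin{lemma}\label{lem:cover}
There is $C_1$ with the following property. For every $J$, if $N$ is large enough, then for some $r\le\tau^{-J}$ the projection of $\Sigma$ to $\C^d$ can be covered by $\tau^{C_1}r^{4-2d}$ balls of radius $r$.
\end{lemma}

\begin{proof}
Divide $\Sigma$ into at most $\tau^C$ classes. The points of a class lie in one cube of side $\tau^{-4}$, and satisfy the same alternative of Lemma~\ref{lem:alt} with the same lines $L_i$.

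Fix a class, a point $(k_0,\lambda_0)$ in it, and the corresponding clusters, with parameters $\sigma_i\le C\tau$. We regard their labels as points of $L_i$. In this proof,
\[
\mathsf E_i=\tfrac12(k_\perp+l_i)^2+e_i
\]
stands for any eigenvalue of the $i$-th cluster, and products run over all choices of these eigenvalues. The clusters are defined for $|\kappa-\kappa_0|\le r_0$ and $|k_\perp-k_{0\perp}|\le\Lambda':=\Lambda/(4R)$. At every point of the class, they contain the eigenvalues named in Lemma~\ref{lem:alt}.

We shall find linear coordinates $\zeta$ for $k-k_0$, a polydisc in these coordinates, and functions $f_1,f_2$ such that:
\begin{itemize}
\item the polydisc contains the ball $|k-k_0|\le c\tau^{-3}$ and has diameter at most $\tau$;
\item after rescaling to the unit polydisc, the hypotheses of Lemma~\ref{lem:thin} hold with $M=\tau^C$ and a fixed $\nu$;
\item $|f_1|+|f_2|\le\tau^C\delta$ on the class.
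\end{itemize}
The result then follows from Lemma~\ref{lem:thin}. Returning to the variable $k$ and summing over the classes costs only a fixed power of $\tau$.

\smallskip
\emph{Case 1: alternative {\rm(A)}, with $l_1,l_2,l_3$ not collinear.}
For $j=1,2$, put
\[
\zeta_j=(l_{j+1}-l_1)\cdot(k-k_0),\qquad f_j=\prod(\mathsf E_{j+1}-\mathsf E_1).
\]
Complete these by orthonormal coordinates orthogonal to $l_2-l_1$ and $l_3-l_1$, with radii $\tau^{-3}$. These two vectors have length at most $C\tau$ and span an area at least $c$. So $|\zeta_j|\le2\tau^{-1/4}$ implies $|k-k_0|\le C\tau^{3/4}=o(\Lambda')$, while $|\kappa-\kappa_0|\le C\tau^{-3}$.

Cauchy's inequalities for the symmetric functions of a cluster show that its eigenvalues $e_i^0$ move by $\O(\sigma_i|\kappa-\kappa_0|^{1/2})$. Together with \eqref{eq:holder}, this shows that the factors of $f_j$ have the form $\zeta_j+a+\O(\tau^{-2/5})$, with at most four constants $a$. Choose the radius for $\zeta_j$ in $[\tau^{-1/4},2\tau^{-1/4}]$, at distance at least $\tau^{-1/4}/10$ from every $|a|$. This gives the lower bound for $f_j$, and at most four zeros by Rouch\'e's theorem. On the class, one factor of $f_j$ is at most $2\delta$.

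\smallskip
\emph{Common setting for the other two cases.}
Put
\[
\zeta_1=\kappa-\kappa_0,\qquad \zeta_2=(l_2-l_1)\cdot(k-k_0),\qquad
f_2=\prod(\mathsf E_2-\mathsf E_1).
\]
Complete these by orthonormal coordinates orthogonal to $\beta$ and $l_2-l_1$, with radii $1$. Let $\rho=\Lambda'/(\tau\ln\tau)$, so that $\rho\to0$ and $\rho=\tau^{-o(1)}$. For $|\zeta_1|\le2\rho$, the factors of $f_2$ have the form $\zeta_2+a+\O(\tau\rho)$, by \eqref{eq:label}. We choose the radius for $\zeta_2$ as in Case~1, now between $\tau\rho\sqrt{\ln\tau}$ and twice this number. Then $|k_\perp-k_{0\perp}|=o(\Lambda')$, and $f_2$ has the required properties.

It remains to construct a holomorphic $f_1$ which is $\O(\tau\delta)$ on the class and satisfies
\begin{equation}\label{eq:f1}
f_1=f^0(\zeta_1)+\O(\tau^{-1/5}),\qquad
\sup_{|\zeta_1|<r_0}|f^0|\le C,\qquad \max_{|\zeta_1|\le r_0/2}|f^0|\ge c,
\end{equation}
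with $f^0$ holomorphic. Indeed, such functions $f^0$ form a compact family which does not contain $0$. So they have at most $\nu$ zeros $a_i$ in $|\zeta_1|\le r_0/2$, and $|f^0|\ge c\prod|\zeta_1-a_i|$ for $|\zeta_1|\le r_0/4$. On some circle of radius in $[\rho,2\rho]$ we then have $|f^0|\ge c\rho^\nu\gg\tau^{-1/5}$, and Rouch\'e's theorem applies to $f_1$.

\smallskip
\emph{Case 2: alternative {\rm(B)}.}
Let $\mathcal D_i$ be the discriminant of the $i$-th cluster divided by $\sigma_i^2$, or $\mathcal D_i=1$ if the cluster has one element. Define
\[
f_1=\prod\big(\mathcal D_1\mathcal D_2\,\d_{\zeta_2}(\mathsf E_2-\mathsf E_1)\big)
=\prod\big(\mathcal D_1\mathcal D_2\,(1+\d_{\zeta_2}e_2-\d_{\zeta_2}e_1)\big).
\]
In a cluster with two elements, $e_i=\bar e_i\pm\frac12\sigma_i\sqrt{\mathcal D_i}$, where $\bar e_i$ is their mean. By \eqref{eq:holder}, the holomorphic functions $\bar e_i$ and $\sigma_i\mathcal D_i$ differ from functions of $\kappa$ by $\O(\tau^{-2/5})$. Cauchy's inequalities give $\sqrt{\mathcal D_i}\,\d_{\zeta_2}e_i=\O(\tau^{-2/5})$, and the same holds for a cluster with one element. So each factor of $f_1$ equals
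\[
\mathcal D_1\mathcal D_2+\O\big(\tau^{-2/5}|\mathcal D_1\mathcal D_2|^{1/2}\big).
\]
In particular $f_1$ is bounded, so it extends holomorphically across $\{\mathcal D_1\mathcal D_2=0\}$. By Lemma~\ref{lem:hill}(c), it satisfies \eqref{eq:f1} with $f^0$ a power of $\mathcal D_1^0\mathcal D_2^0$. On the class, either some $|\mathcal D_i|$ is at most $4\delta^2$, or one of the derivatives $\d_{\zeta_2}(\mathsf E_2-\mathsf E_1)$ is $\O(\delta)$. In both situations $f_1=\O(\delta)$.

\smallskip
\emph{Case 3: alternative {\rm(A)}, with $l_1,l_2,l_3$ collinear.}
In the notation of Lemma~\ref{lem:geom}, put
\[
G=\sum_i\alpha_i\mathsf E_i=\tfrac12\sum_i\alpha_iy_i^2+\sum_i\alpha_ie_i,
\qquad f_1=\prod G\Big/\prod\mu_b ,
\]
where $b$ runs over the triples of labels. Let $f^0$ be the same expression with $e_i^0$ in place of $e_i$. By \eqref{eq:label} and Lemma~\ref{lem:geom}, its factors are
\[
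G_b/\mu_b+\O\Big(\sum_i\sigma_i^{-1/2}\Big),
\]
so they are bounded. Replacing $e_i^0$ by $e_i$ changes a factor by $\O(\sigma_i^{1/2}|e_i-e_i^0|)$. This is $\O(\tau^{-1/5})$: use \eqref{eq:holder} if $\sigma_i\le\tau^{1/2}$, and \eqref{eq:label} otherwise. On the class, one of the functions $G$ is $\O(\tau\delta)$, because $\sum\alpha_i=0$.

Only the lower bound in \eqref{eq:f1} remains. Suppose that $f^0\to0$ on $|\zeta_1|\le r_0/2$ along a sequence of choices of lines, clusters and $\kappa_0$. We pass to subsequences freely. Let $I$ be the set of indices for which $\sigma_i$ stays bounded, so that $\sigma_i\to\infty$ for $i\notin I$. For $i\in I$, we may assume that $\kappa_0+x_i\to X_i$ for one label of the cluster.

Only countably many $\zeta$ give a multiple eigenvalue of some $h(X_i+\zeta)$. Choose $\zeta_*$ with $|\zeta_*|<r_0/2$ such that the vertical half-line above $\zeta_*$ avoids them. Near $\zeta_*$, each $e_i^0$ with $i\in I$ converges to an analytic eigenvalue of $h(X_i+\zeta)$. By Lemma~\ref{lem:hill}(b), this eigenvalue can be continued along the whole half-line. The free eigenvalues separate as $\IM\zeta\to\infty$. So, by \eqref{eq:label}, the continuation has the form
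\[
\tfrac12(X_i+x+\zeta)^2+\theta_i(\zeta),\qquad
\theta_i(\zeta)\to0\ \text{ as }\IM\zeta\to\infty,
\]
for one fixed $x\in|\beta|\Z$. We give this eigenvalue the new label $x_i+x$. Such a relabelling changes $\mu_b$ by $\O(|\alpha_i|)$. By Lemma~\ref{lem:geom}, applied to both labels, it changes $\mu_b$ by a factor bounded above and below.

With the new labels, $G_b/\mu_b$ converges to an affine function $\ell$ of $\zeta$ with $|\ell(0)|+|\ell'|=1$. For $i\in I$, the ratios $\alpha_i/\mu_b$ converge to finite limits $a_i$. For $i\notin I$, the errors $\O(\sigma_i^{-1/2})$ tend to zero. So near $\zeta_*$, each factor of $f^0$ converges to a function of the form $\ell+\sum_{i\in I}a_i\theta_i$. This function is not identically zero, since its continuation along the half-line is $\ell+o(1)$. Hence the product of the limits is not identically zero, which is a contradiction.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:Z}]
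Let $\mathcal P\subset\C^d$ be a complex two-dimensional subspace, and let $t\in[\frac12,1]$. The set $\mathcal Z'\cap\{k\in k^\circ+\mathcal P\}$ has positive dimension at $(k^\circ,\lambda^\circ)$. Apply (MP) with $f=\lambda$ and $O=\{|k-k^\circ|<t\}$. We find a point of $\Sigma$ with
\[
k-k^\circ\in\mathcal P,\qquad |k-k^\circ|=t .
\]
Now choose $\mathcal P$ at random with the unitarily invariant law, and choose $t$ uniformly and independently. A given ball of radius $r$ contains such a $k$ with probability at most $Cr^{2d-4}\cdot r$. So at least $cr^{3-2d}$ balls of radius $r$ are needed to cover the projection of $\Sigma$. This contradicts Lemma~\ref{lem:cover} with $J=C_1+1$, for large $\tau$.
\end{proof}

\section{The semiclassical flow}\label{sec:flow}

\subsection{Real band crossings}
We return to real $k$. Let $\mathcal M\subset\R^{d+1}$ be the set of pairs $(k,\lambda)$ for which $\lambda$ is a multiple eigenvalue. It is a real-analytic set, locally equal to $\{F=\d_\lambda F=0\}$.

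\begin{proof}[Proof of Theorem~\ref{th:bands}]
By Proposition~\ref{prop:Z}, the set $\mathcal Z\cap\R^{d+1}$ has real dimension at most $d-2$. Consider a point of $\mathcal M\setminus\mathcal Z$. Its multiplicity is two. In an analytic orthonormal frame of the corresponding spectral subspace, $H(k)$ has the form
\begin{equation}\label{eq:pauli}
a_0(k)+\mathbf a(k)\cdot\boldsymbol\sigma,
\end{equation}
where $\boldsymbol\sigma$ denotes the Pauli matrices. The discriminant is $4|\mathbf a|^2$, so $d\mathbf a\ne0$ at the point, say $da_1\ne0$.

Locally, $\mathcal M$ is a graph over $\{\mathbf a=0\}$, which is contained in the hypersurface $\{a_1=0\}$. If the local dimension of $\mathcal M$ is $d-1$, then $\mathbf a$ vanishes on this hypersurface. Thus $\mathbf a=a_1\mathbf n$, with $\mathbf n$ analytic and $n_1=1$. The eigenvalues $a_0\pm a_1|\mathbf n|$ and the projectors $\frac12(1\pm\mathbf n\cdot\boldsymbol\sigma/|\mathbf n|)$ are analytic, and the point is regular.

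Conversely, a regular double point is not in $\mathcal Z$, and $\mathcal M$ has dimension $d-1$ there. Therefore
\[
\mathcal E=(\mathcal Z\cap\R^{d+1})\cup\{x\in\mathcal M:\dim_x\mathcal M\le d-2\}.
\]
This set is semianalytic, of dimension at most $d-2$. It is closed because regularity is an open condition.
\end{proof}

The proof also shows that $\dim\mathcal M\le d-1$. So all eigenvalues are simple for almost every $k$.

We use two facts from \cite{BM}. The first is \L ojasiewicz's inequality: on a compact set, the modulus of an analytic function is bounded below by a constant times a power of the distance to its zero set. The second follows from the uniformization theorem: a compact subanalytic set of dimension $j$ can be covered by $C\rho^{-j}$ balls of radius $\rho\le1$.

\begin{lemma}\label{lem:loj}
For each $\lambda_1$ there is $N_0$ with the following property. Consider a branch at $k$ with $E(k)\le\lambda_1$ and with gap $g$. Put $x=(k,E(k))$ and $\rho=\min(\frac12,\dist(x,\mathcal E))$. Then the derivatives of $E$ and $\Pi$ of order at most three are bounded at $k$ by $\rho^{-N_0}$.

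If $g\le\rho^{N_0}$, then the nearest other eigenvalue is an analytic branch $E'$ with the same bounds, and $\dist(x,\mathcal M)\le\rho^{-N_0}g$.
\end{lemma}

\begin{proof}
By periodicity we work in a compact set, covered by finitely many charts for $F$. Here ``polynomial'' means bounded by a fixed power of $1/\rho$.

Let $x_1=(k_1,\lambda)\in\mathcal M$ satisfy $\dist(x_1,\mathcal E)\ge\rho/2$. The sum of the squares of $F$, of $\d_\lambda F$ and of the $2\times2$ minors of $\operatorname{Hess}F$ vanishes only on $\mathcal E$. By \L ojasiewicz's inequality, some minor has a polynomial inverse at $x_1$. In the notation \eqref{eq:pauli}, we have $F=u\cdot((\lambda-a_0)^2-|\mathbf a|^2)$, and the minors at $x_1$ are $\O(|u|^2|d\mathbf a|^2)$. Moreover $|u(x_1)|\le C\gamma$, where $\gamma$ is the minimum of $1$ and the distance from $\lambda$ to the rest of the spectrum. Hence $1/\gamma$ and $1/|d\mathbf a|$ are polynomial.

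On the complex ball of radius $c\gamma$ about $k_1$, the frame and the functions $a_0$, $\mathbf a$ can be taken holomorphic and bounded. Let $a_1$ be the component with the largest gradient at $k_1$. On a smaller ball, of inverse polynomial radius, one partial derivative of $a_1$ has a polynomial inverse, and $\mathbf a$ vanishes on $\{a_1=0\}$. So $\mathbf n=\mathbf a/a_1$ is holomorphic and polynomially bounded. Since $\mathbf n\cdot\mathbf n\ge1$ at $k_1$, the same holds for $(\mathbf n\cdot\mathbf n)^{\pm1/2}$ after a further reduction of the radius. The formulas in the previous proof now give all the assertions for $|x-x_1|\le\rho^{N_1}$, with $N_1$ fixed.

If instead $\dist(x,\mathcal M)>\rho^{N_1}$, then \L ojasiewicz's inequality for $F^2+(\d_\lambda F)^2$ shows that $1/g$ is polynomial. The bounds follow from the perturbation theory of a simple eigenvalue, and the case $g\le\rho^{N_0}$ does not occur if $N_0$ is large.
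\end{proof}

\subsection{Almost every trajectory}
The branches form an analytic manifold with local coordinate $k$. Let $\mathcal X$ be the product of $\R^d_q$ with its quotient by $\Gamma^*$. Then \eqref{eq:flow} defines a local flow on $\mathcal X$ which preserves $dq\,dk$. The number of branches over a given $k$ with $E\le\lambda_1$ is bounded. Since $\nabla E=\jp{\chi,(D+k)\chi}$, we also have
\begin{equation}\label{eq:speed}
|\nabla E|^2\le2(E+\|V_\Gamma\|_\infty).
\end{equation}
The first step below is the usual argument by which a measure preserving flow avoids a set of codimension two; compare \cite{Aiz}.

\begin{lemma}\label{lem:ae}
For almost every point of $\mathcal X$, the trajectory exists for all $t\ge0$ and has the following property. For each integer $\lambda_1$ there are $C$ and $N$ such that, whenever $E(p(t))\le\lambda_1$ on $[0,T]$,
\begin{align}
\dist\big((p(t),E(p(t))),\mathcal E\big)&\ge C^{-1}\jp T^{-N}\qquad(0\le t\le T),\label{eq:avoid}\\
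|\{t\in[0,T]:g(t)\le\delta\}|&\le C\jp T^N\delta\qquad(\delta>0).\label{eq:time}
\end{align}
\end{lemma}

\begin{proof}
Fix $\lambda_1$, and restrict $q_0$ to a bounded set. Up to time $n+1$, as long as $E\le\lambda_1+1$, estimate \eqref{eq:speed} gives
\[
|\dot q|+|\ddot p|\le C,\qquad |q|+|\dot p|+\Big|\frac d{dt}E(p)\Big|\le Cn .
\]
In the corresponding region of $\mathcal X$, the points within $\rho$ of $\mathcal E$ have measure at most $Cn^d\rho^2$. Those within $\rho$ of $\mathcal M$ have measure at most $Cn^d\rho$. By invariance and Fubini's theorem, the initial points that spend a time at least $\theta$ in a set $\mathcal A$ before time $n+1$ have measure at most $(n+1)|\mathcal A|/\theta$.

A trajectory that comes within $\rho$ of $\mathcal E$ either starts within $2\rho$ of $\mathcal E$, or spends a time $c\rho/n$ within that distance. The corresponding initial points have measure at most $Cn^{d+2}\rho$. With $\rho=n^{-d-4}$, the Borel--Cantelli lemma gives \eqref{eq:avoid}.

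Conservation of $E+V$ and \eqref{eq:speed} give $|\dot q|\le C\jp q$. So $q$, $p$ and $E$ are bounded on bounded time intervals. By \eqref{eq:avoid}, on such an interval almost every trajectory stays in a compact subset of $\mathcal X$. Hence almost every trajectory is global.

We turn to \eqref{eq:time}. Consider the trajectories that stay at distance at least $(n+1)^{-d-4}$ from $\mathcal E$ up to time $n+1$, as long as $E\le\lambda_1+1$. Almost every trajectory is among them for large $n$. Lemma~\ref{lem:loj} provides a fixed power $K$ of $n$ with the following property. On each time interval where $g\le1/K$, the function $a=E'(p)-E(p)$ is of class $C^2$, and
\[
|a|=g,\qquad |\dot a|+|\ddot a|\le K,\qquad \dist\big((p,E),\mathcal M\big)\le Kg .
\]
Put $\theta=K^{-2}n^{-d-4}$. Suppose that $|a|\le\theta^2$ and $|\dot a|\le\theta$ at a time $t\le n$ up to which $E\le\lambda_1$. Then $|a|\le3K\theta^2$ on $[t,t+\theta]$. So the trajectory spends a time $\theta$ within $3K^2\theta^2$ of $\mathcal M$. The corresponding initial points have measure at most $Cn^{d+1}K^2\theta=Cn^{-3}$.

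By the Borel--Cantelli lemma, for almost every trajectory, all large $n$ and $T\le n$, we have $|\dot a|>\theta$ wherever $g\le\theta^2$ in $[0,T]$. On every component of $\{g\le\theta^2\}$, except perhaps the first and the last, $a$ runs monotonically through $[-\theta^2,\theta^2]$. Hence there are at most $2+nK/\theta^2$ components. For $\delta\le\theta^2$, each contributes at most $2\delta/\theta$ to \eqref{eq:time}. For $\delta>\theta^2$, the trivial bound $n\le n\delta/\theta^2$ suffices.
\end{proof}

\subsection{Exponential control of the linearized flow}
The Hessian $\nabla^2E$ can be unbounded near $\mathcal E$, so Gronwall's lemma alone is not enough.

\begin{lemma}\label{lem:lyap}
Almost every trajectory satisfying one of the hypotheses of Theorem~\ref{th:main}{\rm(iii)} obeys $\Theta(t)\le Ce^{Ct}$.
\end{lemma}

\begin{proof}
By Ky Fan's principle, $\sum_{j\le n}E_j(k)-\frac n2|k|^2$ is an infimum of affine functions of $k$, so it is concave. Hence the distributional Hessian of each $E_n$ is a Radon measure. It agrees with the pointwise Hessian on the open set of full measure where $E_n$ is simple. So $|\nabla^2E|$ is integrable over $\{|q|\le r,\ E\le r\}\subset\mathcal X$, for every $r$.

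The points whose forward trajectory stays in this set form a forward invariant set of finite measure, on which the flow preserves measure. Birkhoff's theorem gives
\[
\int_0^t|\nabla^2E(p(s))|\,ds\le C(1+t)
\]
for almost every such point. Since $\nabla^2V$ is bounded, Gronwall's lemma gives the claim. If $q$ is bounded, then so is $E$, by conservation of energy, so this covers the first hypothesis. If $\nabla V$ is periodic, we use the same argument with $q$ in the corresponding torus.
\end{proof}

\section{Stability up to Ehrenfest time}\label{sec:stab}

\begin{proposition}\label{prop:stab}
For every solution of \eqref{eq:flow} on $[0,T]$, with the notation of Section~\ref{sec:app},
\[
\sup_{0\le t\le T}\|\psi^\eps(t)-\varphi^\eps(t)\|_{L^2}
\le CM^N\Theta(T)^3\Big(\sqrt\eps\,\jp T+\int_0^T\frac{\eps|\dot p(t)|}{g(t)^2+\eps}\,dt\Big).
\]
\end{proposition}

\begin{proof}
Under Assumption~\ref{hyp:V}, the Hamiltonian in \eqref{eq:S} is essentially self-adjoint on $\mathcal S(\R^d)$, so the evolution is unitary. If $\sqrt\eps\,\Theta(T)>1$, the claim follows from $\|\psi^\eps\|_{L^2}+\|\varphi^\eps\|_{L^2}\lesssim1$. Otherwise, \eqref{eq:conj} and Duhamel's formula give
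\[
\|\psi^\eps(t)-\mathcal WU_{\rm app}(t)\|_{L^2}
\le C\|(U_{\rm app}-v\chi)(0)\|+C\int_0^t\|\mathcal LU_{\rm app}\|\,ds .
\]
Since $\varphi^\eps=\mathcal W(v\chi)$, Lemma~\ref{lem:app} concludes the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:main}]
Discard the $p_0$ for which $E_m(p_0)$ is multiple, and the null sets of Lemmas~\ref{lem:ae} and~\ref{lem:lyap}. None of these depends on $u_0$ or $\eps$.

Suppose that $E(p(t))\le\lambda_1$ on $[0,T]$. By \eqref{eq:speed}, \eqref{eq:avoid} and Lemma~\ref{lem:loj}, we can take $M\le C\jp T^N$. By \eqref{eq:time},
\[
\int_0^T\frac{\eps\,dt}{g(t)^2+\eps}
\le C\jp T^N\int_0^\infty\frac{\eps\,d\delta}{\delta^2+\eps}
\le C\jp T^N\sqrt\eps .
\]
Proposition~\ref{prop:stab} then bounds the error on $[0,T]$ by $C\sqrt\eps\jp T^N\Theta(T)^3$, with new constants that depend on $\lambda_1$ but not on $T$.

For each $T$ some $\lambda_1$ is admissible, which gives (i). If one $\lambda_1$ serves for all $T$, we get (ii). Part (iii) follows from (ii) and Lemma~\ref{lem:lyap}.
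\end{proof}

\begin{remark}
Proposition~\ref{prop:stab} involves no exceptional set. Under the gap assumption of \cite{CS}, we have $g\ge c$, $M\le C\jp T^2$ and $\Theta(T)\le e^{CT}$. So it contains the main theorem of that paper.

For $d=1$ we have $\mathcal E=\emptyset$, so every trajectory is global. Since $\dot p=0$ almost everywhere on $\{g=0\}$, dominated convergence shows that $\psi^\eps-\varphi^\eps\to0$ in $L^2$, locally uniformly in time. This holds for \emph{every} initial point and branch, including those whose trajectory touches a crossing tangentially or remains on it.
\end{remark}

\end{document}
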